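\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bp}{\mathbf p}
\newcommand{\bc}{\mathbf c}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\newcommand{\sEnd}{\underline{\operatorname{End}}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\thick}{\operatorname{thick}}
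\newcommand{\cent}[2]{\mathbf C_{#1}(#2)}
\newcommand{\norm}[2]{\mathbf N_{#1}(#2)}
\newcommand{\zent}[1]{\mathbf Z(#1)}

\begin{document}

\title{Weights and Central Subgroups of Fusion Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a block of a finite group, over an algebraically closed field of characteristic $p$, is derived equivalent to its Brauer correspondent in the centralizer of any central subgroup of its fusion system. This is a derived form of the $Z^*$-theorem for arbitrary blocks and all primes. The proof turns the numerical equality of the Alperin Weight Conjecture into a tilting complex.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $B$ be a block of $kG$, where $G$ is a finite group. The Alperin Weight Conjecture (AWC) counts the simple $B$-modules by means of weights. In the cases that are best understood, this count reflects an equivalence of categories. For instance, the theorem of Navarro and Sambale \cite{NS} on nilpotent weights rests on the Dade--Puig theory above the Glauberman correspondence, which needs a normal subgroup of coprime order. A proof of the blockwise AWC for all finite groups has recently been given in \cite{O}. It counts covers of curves, and it provides no correspondence of modules.

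In this paper we show that, in one general situation, the numbers alone force an equivalence. Let $\F$ be the fusion system of $B$ on a defect group $D$. The \textbf{center} $\zent\F$ consists of the elements of $D$ that are $\F$-conjugate only to themselves. For $Q\le D$, we write $B_Q$ for the block of $k\cent GQ$ determined by the maximal subpair that defines $\F$.

\begin{thmA}
Let $B$ be a block of $kG$ with fusion system $\F$, and let $Z\le\zent\F$. Then $B$ and $B_Z$ are derived equivalent.
\end{thmA}

There is no hypothesis on $G$, on $D$ or on $p$. In particular, $B$ and $B_Z$ have isomorphic Hochschild cohomology rings and integrally equivalent Cartan forms, and they are stably equivalent of Morita type.

It is instructive to look at the principal block first. There the hypothesis forces $G=\mathbf O_{p'}(G)\cent GZ$, and the two blocks are isomorphic. For $p=2$ this is Glauberman's $Z^*$-theorem \cite{G}. For odd $p$ it is a consequence of the classification of finite simple groups (see \cite{GR}). For other blocks no such factorization of $G$ is available, and Theorem~A is a substitute for it. If $G$ does factor in this way, then we are in the setting of the Glauberman correspondence.

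\medskip
The existence of a $Z^*$-theorem for blocks is an old problem (see \cite{Rq} and \cite{Bi}). Biland \cite{Bi} states it in terms of Morita equivalences. Extending work of Brou\'e, he constructs a stable equivalence under a stronger fusion hypothesis and restrictions on $D$. For abelian $D$, Watanabe \cite{W} proved that $B$ and $B_Z$ have equally many irreducible characters. To our knowledge, a derived equivalence was not known even in that case.

Theorem~A does not settle the problem in its strongest form. One expects a Morita equivalence over a $p$-adic ring. Our equivalence is defined over $k$, and we prove neither that it lifts nor, in general, that it can be chosen to be a Morita equivalence.

\medskip
Weights enter the proof only through one equality. As usual, $k(B)=\dim\zent B$ is the number of irreducible complex characters of $B$, and $l(B)$ is the number of simple $B$-modules.

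\begin{thmB}
Let $B$ be a block of $kG$ with fusion system $\F$, and let $Z\le\zent\F$. Then $k(B)\ge k(B_Z)$, with equality if and only if $B$ and $B_Z$ are derived equivalent.
\end{thmB}

The inequality goes back to K\"ulshammer, Okuyama and Watanabe \cite{KOW}, and we reprove it on the way. Theorem~B uses neither \cite{O} nor the classification. Since AWC gives $k(B)=k(B_Z)$, Theorem~A follows from Theorem~B and \cite{O}.

The idea of the proof is as follows. Suppose that $Z=\langle x\rangle$ has order $p$. If $k(B)=k(B_Z)$, then $x$ is the image of a central unit $u$ of $B$ under the Brauer homomorphism. (The relevance of central units to the $Z^*$-theorem was pointed out by Robinson \cite{Ro}.) The element $y=x-u$ satisfies $y^p=0$. We show that $y$ and $y^{p-1}$, acting on a suitable projective $B$-module, encode the differentials of a tilting complex. To rule out self-extensions of this complex we use the rigidity of blocks over $p$-adic rings, in the spirit of Eisele \cite{E}.

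\medskip
Section~2 collects the results on blocks that we quote. Section~3 contains four general lemmas. Theorems A and B are proved in Section~4. The last section treats abelian defect groups and blocks with one simple module.

\section{Review of blocks and transfer}

Modules are finitely generated right modules unless we say otherwise. Let $B=kGe$ be a block, and fix a maximal $B$-subpair $(D,e_D)$ with fusion system $\F$. For $Q\le D$, let $e_Q$ be the block idempotent with $(Q,e_Q)\le(D,e_D)$, so that $B_Q=k\cent GQe_Q$. If $Q$ is abelian and fully centralized, then $B_Q$ has defect group $\cent DQ$ and fusion system $\cent\F Q$, and $(B_Q)_R=B_{QR}$ for $R\le\cent DQ$. If $Z\le\zent\F$, then $Z\le\zent D$ and $\cent\F Z=\F$. All this can be found in Parts I and IV of \cite{AKO}. We shall also use Brauer's formula
\begin{equation}\label{brauer}
k(B)=\sum_w l(B_{\langle w\rangle}),
\end{equation}
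where $w$ runs over fully centralized representatives of the $\F$-classes of elements of $D$.

A \textbf{$B$-weight} is a pair $(Q,\gamma)$, where $Q$ is a $p$-subgroup of $G$ and $\gamma$ is an irreducible character of $\norm GQ/Q$ of $p$-defect zero whose block of $\norm GQ$ induces $B$.

\begin{thm}[Blockwise AWC]\label{awc}
The number of $G$-conjugacy classes of $B$-weights is $l(B)$.
\end{thm}

\begin{proof}
This is the main theorem of \cite{O}.
\end{proof}

By a \textbf{source idempotent} we mean a primitive idempotent $i$ of $B^D$ such that $\Br_D(i)e_D\ne0$.

\begin{thm}[Puig]\label{puig}
Let $i$ be a source idempotent of $B$.
\begin{enumerate}[(a)]
\item If $D\le H\le G$ and $j$ is a primitive idempotent of $B^H$ with $ij=ji=i$, then $j\in\Tr_D^H(B^DiB^D)$.
\item The $k[D\times D]$-module $iBi$ is a permutation module with point stabilizers of the form $\{(q,\psi(q))\mid q\in Q\}$, where $\psi\colon Q\to D$ is a morphism in $\F$.
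\end{enumerate}
\end{thm}

\begin{proof}
See Theorem~18.3 of \cite{T} and Theorem~8.7.1 of \cite{L2}.
\end{proof}

Let $R$ and $S$ be symmetric algebras with symmetrizing forms $s_R$ and $s_S$. (For a block we always take the coefficient of the identity.) Let $X$ be an $(R,S)$-bimodule that is projective on both sides. Write $\tr\colon\End_S(X)\to k$ for the Hattori--Stallings trace followed by $s_S$, and define $\tau_X\colon\End_S(X)\to R$ by
\[s_R(r\,\tau_X(a))=\tr(ra)\qquad(r\in R).\]
The \textbf{transfer} $t_X$ is the composite
\[\HH^n(S)\to\operatorname{Ext}^n_{R^{\rm op}\otimes S}(X,X)\cong\HH^n(R,\End_S(X))\xrightarrow{\ \tau_X\ }\HH^n(R).\]

We need it in two degrees only. In degree $0$, it applies $\tau_X$ to the multiplication by a central element of $S$. In degree $2$, a class $\zeta$ corresponds to a flat deformation $S'$ of $S$ over $k[t]/(t^2)$. Lift $X$ to a projective $S'$-module $X'$, lift the action of $R$ to a linear map $\sigma\colon R\to\End_{S'}(X')$, and write
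\begin{equation}\label{cocycle}
\sigma(r)\sigma(r')-\sigma(rr')=t\,\omega(r,r'),\qquad\omega(r,r')\in\End_S(X).
\end{equation}
Then $t_X(\zeta)$ is the class of the cocycle $\tau_X\circ\omega$.

\begin{thm}[Linckelmann]\label{transfer}
We have $t_R={\rm id}$, $t_{X\oplus Y}=t_X+t_Y$ and $t_{X\otimes_SY}=t_X\circ t_Y$, whenever these are defined.
\end{thm}

\begin{proof}
See Proposition~2.11 of \cite{L1}.
\end{proof}

Let $K(R)$ be the homotopy category of bounded complexes of projective $R$-modules. We write $\Hom_K$ for its morphisms, and $\thick(X)$ for the thick subcategory generated by an object $X$ of a triangulated category. If $R$ is symmetric, then $\Hom_K(T,U)$ is dual to $\Hom_K(U,T)$.

\begin{thm}[Rickard]\label{rickard}
Suppose that $T\in K(R)$ satisfies $R\in\thick(T)$ and $\Hom_K(T,T[n])=0$ for all $n\neq0$. Then $R$ and $\End_K(T)$ are derived equivalent. Derived equivalent algebras have isomorphic centers.
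\end{thm}

\begin{proof}
See Theorem~6.4 and Proposition~9.2 of \cite{Ri}.
\end{proof}

\section{Preliminaries}

Let $\Lambda=k[y]/(y^p)$, and let $R$ be a finite-dimensional algebra. We denote by $\E(R)$ the category of $R\otimes\Lambda$-modules that are projective over $R$. It is a Frobenius category, and we write $\T(R)$ for its stable category. We regard $R$ as an object with $y=0$. For $X,X'\in\E(R)$ and $a\in\Hom_R(X,X')$, put $\partial a=ya-ay$. Then
\[\partial^{p-1}a=\sum_{n=0}^{p-1}y^nay^{p-1-n},\]
and by Higman's criterion the morphisms in $\T(R)$ are
\[\sHom(X,X')=\ker\partial/\im\partial^{p-1}.\]

A \textbf{$p$-complex} is an object $X$ of $\E(R)$ with a grading $X=\bigoplus X_n$ by $R$-submodules such that $yX_n\subseteq X_{n+1}$ (see \cite{IKM} for the general theory). We put $X\langle r\rangle_n=X_{n-r}$. A bounded complex $T$ of projective $R$-modules gives the $p$-complex
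\[\bp T\colon\qquad\cdots\to T^0\xrightarrow{d}T^1=T^1=\cdots=T^1\xrightarrow{d}T^2\xrightarrow{d}T^3=\cdots,\]
where $T^{2m}$ is in degree $pm$ and every odd term occurs $p-1$ times.

\begin{lem}\label{pcomplex}
The functor $\bp$ is fully faithful from complexes to $p$-complexes with morphisms of degree $0$. It induces a triangle functor $K(R)\to\T(R)$. The homogeneous part of degree $n$ of $\sHom(\bp T,\bp U)$ is naturally isomorphic to
\[\begin{cases}\Hom_K(T,U[2m])&\text{if }n=pm,\\ \Hom_K(T,U[2m-1])&\text{if }n=pm-1,\\0&\text{otherwise.}\end{cases}\]
\end{lem}

\begin{proof}
For a $p$-complex $X$, let $\bc_nX$ be the complex
\[\cdots\to X_n\xrightarrow{y}X_{n+1}\xrightarrow{y^{p-1}}X_{n+p}\xrightarrow{y}X_{n+p+1}\to\cdots\]
with $X_n$ in degree $0$. A morphism $\bp T\to X$ of degree $n$ is determined by its components in the degrees $pm$ and $pm+1$, and these form an arbitrary chain map $T\to\bc_nX$. As $\bc_0\bp$ is the identity, the first assertion follows.

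The functors $\bp$ and $\bc_n$ are exact. The first takes contractible complexes to projective $p$-complexes, and the second does the opposite. Hence they induce triangle functors, and the adjunction passes to the stable categories. Finally, $\bc_n\bp U$ is isomorphic to $U[2m]$ if $n=pm$ and to $U[2m-1]$ if $n=pm-1$. For all other $n$, every second differential is an identity map, so the complex is contractible.
\end{proof}

The next lemma produces our complex.

\begin{lem}\label{complex}
Let $R$ be symmetric, let $M\in\E(R)$, and put $A=\End_R(M)$. Suppose that $A=b\oplus N$, where $b$ is a subalgebra of $\ker\partial$ and $N$ is a $\partial$-stable $b$-bimodule. Assume that $N$ is free over $k[\partial]/(\partial^p)$ and that $y\in N$. Then $M\cong\bp T$ in $\E(R)$ for a complex $T$ such that $\Hom_K(T,T[n])=0$ for all odd $n$. Moreover,
\[b\cong\sEnd(M)\cong\bigoplus_{m\in\Z}\Hom_K(T,T[2m])\]
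as algebras.
\end{lem}

\begin{proof}
Since $N$ is free, we have
\[\ker\partial=b\oplus\im\partial^{p-1}\qquad\text{and}\qquad\ker\partial^{p-1}=b\oplus\im\partial.\]
In particular $b\cong\sEnd(M)$. Also, $y=\partial^{p-1}a$ for some $a\in N$.

\smallskip
\emph{Step 1: a grading by $k$.} Put $h=-\partial^{p-2}a\in N$. Then $[h,y]=y$, so $\ad h$ stabilizes the kernels and the images of the powers of $\partial$. It maps $b$ into $N\cap\ker\partial=\im\partial^{p-1}$. Hence it acts as zero on $\ker\partial/\im\partial^{p-1}$ and on $\ker\partial^{p-1}/\im\partial$. These properties pass to the semisimple part $h_0$ of $h$. Let $A_{(\mu)}$ be the $\mu$-eigenspace of $\ad h_0$. Then $y\in A_{(1)}$, the algebra $\sEnd(M)$ is the image of $A_{(0)}\cap\ker\partial$, and
\begin{equation}\label{rigid}
A_{(1)}\cap\ker\partial^{p-1}=\partial A_{(0)}.
\end{equation}

\smallskip
\emph{Step 2: a grading by $\Z$.} The algebraic group $A_{(0)}^\times$ acts by conjugation on the scheme $Y=\{y'\in A_{(1)}\mid y'^p=0\}$. The left side of \eqref{rigid} is the tangent space of $Y$ at $y$, and the right side is tangent to the orbit of $y$. So this orbit is open in $Y$. The scalars $s\in k^\times$ for which $sy$ lies in it form an open subgroup of $k^\times$, which must be the whole group. Thus the algebraic group
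\[\{(g,s)\in A_{(0)}^\times\times k^\times\mid gyg^{-1}=sy\}\]
maps onto $k^\times$, and so does one of its maximal tori. We obtain a cocharacter $\nu\colon k^\times\to A_{(0)}^\times$ and an integer $m\neq0$ with $\nu(s)y\nu(s)^{-1}=s^my$.

The simultaneous eigenspaces of $h_0$ and $\nu$ grade $M$ by $k\times\Z$, and $y$ has degree $\alpha=(1,m)$, which has infinite order. Choose a transversal $\mathcal A$ of $\Z\alpha$ in $k\times\Z$ whose first coordinates all lie in one fixed transversal of $\mathbb F_p$ in $k$. Let $M_n$ be the sum of the components of degree $\gamma+n\alpha$ with $\gamma\in\mathcal A$. This makes $M$ a $p$-complex. The elements of $A_{(0)}$ preserve the first coordinate, and hence they preserve $n$ modulo $p$. Consequently,
\begin{equation}\label{degrees}
\sEnd(M)\text{ is concentrated in degrees divisible by }p.
\end{equation}

\smallskip
\emph{Step 3: passing to a complex.} We may replace $a$ by its component of degree $2-p$, keeping $y=\partial^{p-1}a$. Let $\widetilde M=\bigoplus_{r=0}^{p-1}(\bp\bc_rM)\langle r\rangle$. Explicitly,
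\[\widetilde M_n=M_n\oplus M_n\oplus M_{n-1}\oplus\cdots\oplus M_{n-p+2},\]
and $y$ acts by
\[(m_0,\dots,m_{p-1})\mapsto(y^{p-1}m_{p-1},\,ym_0,\,m_1,\dots,m_{p-2}).\]
Put $a_0=1-\sum_{n=0}^{p-2}y^nay^{p-2-n}$. From $y=\partial^{p-1}a$ we get $a_0y=y^{p-1}a$ and $ya_0=ay^{p-1}$. Therefore
\begin{align*}
M\to\widetilde M,&\qquad m\mapsto(a_0m,\,ay^{p-2}m,\dots,aym,\,am),\\
\widetilde M\to M,&\qquad(m_0,\dots,m_{p-1})\mapsto m_0+\sum_{n=1}^{p-1}y^{n-1}m_n
\end{align*}
are morphisms of degree $0$, and their composite is the identity of $M$. By the Krull--Schmidt theorem and Lemma~\ref{pcomplex},
\[M\cong\bigoplus_{r=0}^{p-1}(\bp T_r)\langle r\rangle\]
for certain complexes $T_r$. If $p=2$, then $(\bp T_1)\langle1\rangle\cong\bp(T_1[-1])$, and we may assume that $T_1=0$.

Suppose that $\Hom_K(T_r,T_s[n])\ne0$ for some odd $n$. By Lemma~\ref{pcomplex} and \eqref{degrees}, we have $s-r\equiv1\pmod p$. By duality, also $\Hom_K(T_s,T_r[-n])\ne0$, and so $r-s\equiv1\pmod p$. This forces $p=2$ and $r\ne s$, which we have excluded. Hence $T=\bigoplus T_r$ has no self-extensions of odd degree. Forgetting the gradings, $M\cong\bp T$, and the last assertion follows from Lemma~\ref{pcomplex}.
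\end{proof}

The remaining two lemmas use that $b$ is a block of a finite group. A grading of $b$ induces a grading of each $\HH^n(b)$.

\begin{lem}\label{inner}
Let $b$ be a block of $kC$, where $C$ is a finite group. Suppose that $b=\bigoplus b_m$ is a $\Z$-grading for which $\HH^2(b)$ is concentrated in degree $0$. Write $1=\varepsilon_1+\cdots+\varepsilon_l$ with orthogonal primitive idempotents of $b_0$. Then there are integers $n_r$ such that $\varepsilon_rb\varepsilon_s\subseteq b_{n_r-n_s}$ for all $r,s$.
\end{lem}

\begin{proof}
Let $\mathcal O$ be the ring of Witt vectors of $k$, and let $R$ be the block of $\mathcal OC$ with $R/pR=b$. Lift the grading of $b$ to a grading of the $\mathcal O$-module $R$, and let $\mu_m$ be the component of degree $m$ of the multiplication. Suppose that $\mu_m\equiv0\pmod{p^n}$ for all $m\ne0$, as is the case for $n=1$. By associativity, $p^{-n}\mu_m$ reduces to a $2$-cocycle of $b$ of degree $m$. For $m\neq 0$ this is a coboundary. Hence we can change the grading by a linear automorphism congruent to $1$ modulo $p^n$ and achieve $\mu_m\equiv0\pmod{p^{n+1}}$ for all $m\ne0$. In the limit, $R=\bigoplus R_m$ becomes a graded algebra. We lift the $\varepsilon_r$ to orthogonal idempotents of $R_0$.

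Since $\mathcal OC$ is a permutation lattice under conjugation, $\HH^1(\mathcal OC)=0$. So the derivation of $R$ that multiplies $R_m$ by $m$ equals $\ad h$ for some $h\in R$. From $[h,h]=0$ we get $h\in R_0$, and $h$ commutes with every $\varepsilon_r$. Let $c_r\in k$ be the residue of $h\varepsilon_r$ in the local ring $\varepsilon_rR_0\varepsilon_r$. The only eigenvalue of $\ad h$ on $\varepsilon_rb\varepsilon_s$ is $c_r-c_s$. Thus $\varepsilon_rR_m\varepsilon_s\ne0$ implies that $m=c_r-c_s$ in $k$. As $R$ is indecomposable, there are integers $n_r$ such that $m\equiv n_r-n_s\pmod p$ for all these triples $(r,m,s)$.

Now give $\varepsilon_rR_m\varepsilon_s$ the degree $(m-n_r+n_s)/p$. This is a new grading of $R$ with the same rings $\varepsilon_rR_0\varepsilon_r$, so we can repeat the argument. It follows that the finite system of equations
\[n_r-n_s=m\qquad(\varepsilon_rR_m\varepsilon_s\neq0)\]
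is solvable modulo every power of $p$. Such a system is solvable exactly when the signed sum of the right sides vanishes along every cycle of the associated graph. Hence it is solvable in $\Z$.
\end{proof}

\begin{lem}\label{split}
Let $b$ be a block of $kC$. Every object of $\T(b)$ is a direct sum $Y_0\oplus Y_1$, where $Y_0\in\thick(b)$ and $\sHom(b,Y_1[n])=0$ for all $n$.
\end{lem}

\begin{proof}
We work in the stable module category of $kC\otimes\Lambda$, viewed as the quotient of the bounded derived category by the perfect complexes. Let $Y\in\T(b)$ be indecomposable. The periodic bimodule resolution of $\Lambda$ gives an exact sequence
\[0\to Y\to Y\otimes\Lambda\to Y\otimes\Lambda\to Y\to0\]
whose middle terms are projective. Hence $Y[2]\cong Y$.

Let $\zeta_1,\dots,\zeta_r$ be a homogeneous system of parameters of $H^*(C,k)$, of even degrees $d_1,\dots,d_r$. Tensoring with $\zeta_n\colon k\to k[d_n]$ is a natural transformation, and it vanishes on $b$. Since $\sEnd(Y)$ is local, $\zeta_n$ is either invertible or nilpotent on $Y$. If some $\zeta_n$ is invertible on $Y$, then by naturality there are no nonzero morphisms from $b$ to the shifts of $Y$.

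Otherwise, after passing to powers, we may assume that every $\zeta_n$ vanishes on $Y$. Let $L$ be the tensor product of the cones of the $\zeta_n$. Then $Y$ is a direct summand of a shift of $Y\otimes L$. By Carlson's theory, $L$ is a perfect complex of $kC$-modules (see Sections 5.9 and 5.14 of \cite{Be}). So $Y\in\thick(Y\otimes kC)$. The module $Y\otimes kC$ is filtered by free $kC$-modules on which $y$ acts as zero. Therefore $Y\in\thick(kC)$, and projecting to the block we get $Y\in\thick(b)$.
\end{proof}

\section{Proofs}

Until the end of Theorem~\ref{main} we fix $x\in\zent\F$ such that $x\notin\zent G$ and $x^p\in\zent G$. We write
\[C=\cent Gx,\qquad f=e_{\langle x\rangle},\qquad b=kCf.\]
Let $\beta\colon kG\to kC$ be the truncation map. It is a homomorphism of $kC$-bimodules, and on the fixed points of $x$ it is the Brauer homomorphism.

The idempotent $ef\in B^C$ satisfies $\beta(ef)=f$, and $f$ is primitive in $\zent{kC}$. So there is a primitive idempotent $j=jf$ of $B^C$ with $\beta(j)=f$. Put
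\[M=jB,\qquad A=jBj=\End_B(M),\qquad N=A\cap\ker\beta.\]
Then $M$ is a $(b,B)$-bimodule that is projective on both sides. We identify $b$ with the subalgebra $bj$ of $A$, and obtain the bimodule decomposition $A=b\oplus N$. For $a\in A$, let $\partial a=xa-ax$.

The fusion hypothesis is used in the following lemma.

\begin{lem}\label{free}
With $y$ acting as $\partial$, the right $b$-module $N$ is a projective $b\otimes\Lambda$-module.
\end{lem}

\begin{proof}
We have $\Br_D(j)e_D=\Br_D(f)e_D=e_D$. Hence there is a source idempotent $i$ with $ij=ji=i$. By Theorem~\ref{puig}(a) and Higman's criterion, $jB$ is a summand of a sum of copies of $kC\otimes_{kD}iB$, and similarly for $Bj$. So the $k[C\times C]$-module $A=jB\otimes_BBj$ is a summand of a sum of copies of
\[V=kC\otimes_{kD}iBi\otimes_{kD}kC.\]
By Theorem~\ref{puig}(b), $V$ is a permutation module whose point stabilizers are conjugate to subgroups $\{(q,\psi(q))\mid q\in Q\}$ with $\psi$ in $\F$. The powers of $x$ are fixed by $C$ and by every such $\psi$ whose domain contains them. Thus, if a point stabilizer contains $(x^n,c)$, then $c=x^n$.

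The element $(x^p,x^p)$ acts trivially on $V$. Let
\[H=(\langle x\rangle\times C)/\langle(x^p,x^p)\rangle=\langle v\rangle\times C,\]
where $v$ is the image of $(x,x)$ and has order $p$. We have shown that the point stabilizers in $H$ are $1$ or $\langle v\rangle$. So every indecomposable $kH$-summand of $A$ is projective or is centralized by $v$.

As a $k\langle v\rangle$-module, $A$ is a summand of $kG$, and hence it is a sum of trivial and free modules. The number of trivial summands is the dimension of the Brauer quotient $\beta(j)kC\beta(j)=b$. All of them are accounted for by the summand $b$ of $A$. Therefore $N$ is free over $k\langle v\rangle$, and hence projective over $kH$. Finally, $\partial a=(va-a)x$, so sending $y$ to $\partial$ identifies $kC\otimes\Lambda$ with $kH$.
\end{proof}

Notice that $\tau_M$ is the restriction of $\beta$ to $A$. In degree $0$, the transfer $t_M$ is therefore the algebra homomorphism
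\[\zent B\to\zent b,\qquad\zeta\mapsto\beta(\zeta j)=f\Br_{\langle x\rangle}(\zeta).\]

\begin{lem}\label{onto}
The map $t_M\colon\HH^n(B)\to\HH^n(b)$ is surjective for $n=0$ and $n=2$.
\end{lem}

\begin{proof}
By Theorem~\ref{transfer}, $t_M\circ t_{Bj}=t_A={\rm id}+t_N$. So it suffices to show that $t_N=0$ in these degrees.

Let $E=\End_b(N)$, where $b$ acts on the right, and let $E_0=\End_{b\otimes\Lambda}(N)$. The left action of $b$ commutes with $\partial$, so it maps $b$ into $E_0$. For $c\in b$ and $a\in E$ we have
\[\tr(c[\partial,a])=\tr([\partial,ca])=0.\]
Hence $\tau_N$ vanishes on $[\partial,E]$. By Lemma~\ref{free} and Higman's criterion, $E_0=(\ad\partial)^{p-1}E\subseteq[\partial,E]$. Thus $\tau_N(E_0)=0$.

Right multiplication by a central element of $b$ lies in $E_0$, and this settles $n=0$. Now let $b'$ be a flat deformation of $b$ over $k[t]/(t^2)$. We can lift $N$ to a projective $b'\otimes\Lambda$-module $N'$, and every element of $E_0$ lifts to a $b'\otimes\Lambda$-endomorphism of $N'$. So in \eqref{cocycle} we may choose $\sigma$ to commute with $y$. Then $\omega$ takes values in $E_0$, and $\tau_N\circ\omega=0$.
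\end{proof}

Theorem~B will follow by induction from the next result.

\begin{thm}\label{main}
We have $k(B)\ge k(b)$. If equality holds, then $B$ and $b$ are derived equivalent.
\end{thm}

\begin{proof}
The inequality is the case $n=0$ of Lemma~\ref{onto}. Suppose that equality holds, so that $t_M\colon\zent B\to\zent b$ is an algebra isomorphism. Let $u\in\zent B$ be the preimage of $xf$. Both $u^p$ and $x^pe$ map to $x^pf$, and so they are equal. Put
\[y=(x-u)j\in A.\]
Then $y^p=0$, the element $y$ commutes with $b$, and $\beta(y)=0$. Also, $ya-ay=\partial a$ for all $a\in A$. Hence $M$ is an object of $\E(B)$, and by Lemma~\ref{free} the hypotheses of Lemma~\ref{complex} hold. We may therefore identify $M$ with $\bp T$, where $T$ has no self-extensions of odd degree. The algebra $b\cong\sEnd(M)$ acquires the grading
\[b_m=\Hom_K(T,T[2m]).\]
The elements of $\zent B$ act on $T$ in degree $0$. Since they map onto $\zent b$, we have
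\begin{equation}\label{center}
\zent b\subseteq b_0.
\end{equation}

\smallskip
\emph{Step 1: $\HH^2(b)$ is concentrated in degree $0$.} Let $\xi\in\HH^2(B)$, and let $B'$ be the corresponding deformation over $k[t]/(t^2)$. Lift the terms of $T$ to projective $B'$-modules, and lift the differential $d$ to a map $d'$. Then $d'^2=t\,o$ for a chain map $o\colon T\to T[2]$. Let $g\colon T\to T[2m]$ be a chain map with a lift $g'$, and write $d'g'-g'd'=t\eta$. Then
\[og-go=d\eta+\eta d.\]
So the class of $o$ is a central element of $b$ of degree $1$. It vanishes by \eqref{center}. Hence we can adjust $d'$ so that $d'^2=0$, and $T$ lifts to a complex $T'$ of projective $B'$-modules.

Since $T$ has no self-extensions of odd degree, the long exact cohomology sequence shows that $T'$ has none either, and that
\[b'=\bigoplus_m\Hom_K(T',T'[2m])\]
is a flat deformation of $b$. It is graded, with $t$ of degree $0$. So its class in $\HH^2(b)$ has degree $0$.

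We claim that this class is $t_M(\xi)$. The projective $B'$-module $M'=\bp T'$ lifts $M$, and $b'=\sEnd(M')$ by Lemma~\ref{pcomplex}. Reduction modulo $t$ is surjective on $\sEnd(M')$ and on $\im\partial^{p-1}$, and hence on $\ker\partial$. So the inclusion of $b$ in $A$ lifts to a linear map $\sigma\colon b\to\End_{B'}(M')$ whose values commute with $y$. The cocycle $\omega$ of \eqref{cocycle} then takes values in $\ker\partial$. On $\ker\partial$, the quotient map to $\sEnd(M)=b$ is $\beta$. Thus $\beta\circ\omega=\tau_M\circ\omega$ is a cocycle for $b'$, as claimed. Step~1 now follows from Lemma~\ref{onto}.

\smallskip
\emph{Step 2: removing the self-extensions.} Write $T=T_1\oplus\cdots\oplus T_l$ with indecomposable objects of $K(B)$. By Step~1 and Lemma~\ref{inner}, there are integers $n_r$ such that $\Hom_K(T_s,T_r[2m])=0$ unless $m=n_r-n_s$. Hence
\[\widehat T=\bigoplus_rT_r[2n_r]\]
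has no self-extensions of nonzero degree, and $\End_K(\widehat T)\cong b$. By Theorem~\ref{rickard}, it remains to show that $B\in\thick(T)$.

\smallskip
\emph{Step 3: $B\in\thick(M)$ in $\T(B)$.} Consider the functors
\[F=-\otimes_bM\colon\E(b)\to\E(B),\qquad F'=\Hom_B(M,-)\colon\E(B)\to\E(b),\]
where $y$ acts on their values by $y\otimes1+1\otimes y$ and by $\partial$, respectively. They are exact and preserve projective objects, and $F$ is left adjoint to $F'$. So they induce adjoint triangle functors on the stable categories. The unit $b\to F'Fb=A$ has cokernel $N$, which is projective by Lemma~\ref{free}. Therefore the unit is an isomorphism on $\thick(b)$.

Write $F'B=Y_0\oplus Y_1$ as in Lemma~\ref{split}. Complete the adjoint of the inclusion of $Y_0$ to a triangle
\[FY_0\to B\to X\to FY_0[1].\]
As $M=Fb$, the map $\sHom(M,FY_0[n])\to\sHom(M,B[n])$ is identified with
\[\sHom(b,Y_0[n])\to\sHom(b,F'B[n]),\]
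which is bijective. So $\sHom(M,X[n])=0$ for all $n$. Since $B\otimes\Lambda$ is symmetric, Tate duality gives $\sHom(X,M[n])=0$ as well. Now $FY_0\in\thick(M)$. Hence the triangle splits, and there are no nonzero morphisms between $FY_0$ and $X$ in either direction. The algebra $\sEnd(B)=B$ is indecomposable, and thus $X=0$ or $FY_0=0$. In the second case $\sHom(M,B[n])=0$ for all $n$. By Lemma~\ref{pcomplex}, this would give $T=0$ in $K(B)$, contrary to $b\neq 0$. Therefore $B\cong FY_0\in\thick(M)$.

\smallskip
\emph{Step 4: $B\in\thick(T)$ in $K(B)$.} Put $U_0=B$, and choose triangles
\[V_n\to U_n\xrightarrow{g_n}U_{n+1}\to V_n[1]\]
in $K(B)$, where $V_n$ is a finite sum of shifts of $T$ and every morphism from a shift of $T$ to $U_n$ factors through $V_n$. Then $g_n$ annihilates all morphisms from shifts of $T$. By Lemma~\ref{pcomplex}, $\bp g_n$ annihilates all morphisms from shifts of $M$.

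By Step~3, $B$ is a summand of an object built from shifts of $M$ by finitely many extensions. Induction on the number of extensions (the ghost lemma) shows that $\bp(g_n\cdots g_0)=0$ for large $n$. The functor $\bp\colon K(B)\to\T(B)$ is faithful by Lemma~\ref{pcomplex}, so $g_n\cdots g_0=0$. The cone of this composite lies in $\thick(T)$ and has $B[1]$ as a summand. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $B$ and $B_Z$ are derived equivalent, then $k(B)=k(B_Z)$ by Theorem~\ref{rickard}. We prove the other assertions by induction on $|G|$. If $Z\le\zent G$, then $B_Z=B$. Otherwise, choose $x\in Z\setminus\zent G$ with $x^p\in\zent G$, and let $b=B_{\langle x\rangle}$. This is a block of a proper subgroup of $G$. Its fusion system is $\F$, and $b_Z=B_Z$. By Theorem~\ref{main} and induction,
\[k(B)\ge k(b)\ge k(B_Z).\]
If $k(B)=k(B_Z)$, then both inequalities are equalities, and the three blocks are derived equivalent.
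\end{proof}

To obtain Theorem~A, we compare weights.

\begin{lem}\label{weights}
If $Z\le\zent\F$, then $l(B)=l(B_Z)$.
\end{lem}

\begin{proof}
For $Q\le D$, let $z(Q)$ be the number of irreducible characters of $\norm G{Q,e_Q}/Q$ of $p$-defect zero that lie over the block $e_Q$. By the Fong--Reynolds correspondence, the number of classes of $B$-weights is $\sum z(Q)$, where $Q$ runs over representatives of the $\F$-classes of subgroups of $D$.

Suppose that $z(Q)\ne0$. A character of $p$-defect zero lies only over characters of $p$-defect zero of a normal subgroup. Applying this to $Q\cent GQ/Q$, we see that $e_Q$ has defect group $\zent Q$. Hence $\cent DQ\le Q$, and in particular $Z\le Q$. The same holds for the subgroups $Q$ that contribute to the corresponding sum for $B_Z$.

If $Z\le Q\le D$, then $\norm G{Q,e_Q}$ centralizes $Z$, because it acts on $Q$ by morphisms of $\F$. So the number $z(Q)$ is the same for $B$ and for $B_Z$. Since both blocks have fusion system $\F$, they have equally many classes of weights. Now apply Theorem~\ref{awc} to both.
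\end{proof}

\begin{proof}[Proof of Theorem A]
Let $w\in D$ be fully centralized. The block $B_{\langle w\rangle}$ has fusion system $\cent\F w$, whose center contains $Z$. By Lemma~\ref{weights},
\[l(B_{\langle w\rangle})=l(B_{\langle w\rangle Z})=l((B_Z)_{\langle w\rangle}).\]
Summing over $w$ and using \eqref{brauer} for $B$ and for $B_Z$, we get $k(B)=k(B_Z)$. The result follows from Theorem~B.
\end{proof}

\section{Two special cases}

For abelian defect groups, the equality needed in Theorem~B was known long before AWC. So the next result does not depend on \cite{O}.

\begin{cor}
Suppose that $D$ is abelian, and let $Z=\cent D{\norm G{D,e_D}}$. Then $B$ and $B_Z$ are derived equivalent. In particular, Brou\'e's abelian defect group conjecture over $k$ holds for $B$ if and only if it holds for $B_Z$.
\end{cor}

\begin{proof}
Since $D$ is abelian, $\norm G{D,e_D}$ controls fusion, and so $Z=\zent\F$. By \cite{W}, we have $k(B)=k(B_Z)$. Hence Theorem~B applies. As $\norm G{D,e_D}\le\cent GZ$, the Brauer correspondents of $B$ and of $B_Z$ in the normalizers of $D$ are both Morita equivalent to $k\norm G{D,e_D}e_D$.
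\end{proof}

For blocks with one simple module, we do obtain the Morita equivalence that is expected in general.

\begin{cor}
Suppose that $l(B)=1$, and let $Z\le\zent\F$. Then $B$ and $B_Z$ are Morita equivalent.
\end{cor}

\begin{proof}
By Theorem~A and \cite{Ri}, $B_Z$ is the endomorphism algebra of a tilting complex $T$ over the basic algebra of $B$, which is local. We may assume that the terms of $T$ are free and that its differentials have image in the radical. Let $m$ and $n$ be the lowest and the highest degree of $T$. A map $T^m\to T^n$ whose image is not in the radical defines a nonzero element of $\Hom_K(T,T[n-m])$. Hence $m=n$, and $T$ is a shifted free module.
\end{proof}

\end{document}
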